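\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\sqrt{-1}}

\begin{document}

\title{Optimal Tverberg theorems \\ for parts of equal size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The generalized van Kampen--Flores theorem (Theorem \ref{thm:vkf}) says that, for a prime power $r$, adding $r-1$ points to the number required by Tverberg's theorem guarantees a Tverberg partition into $r$ parts of equal size. The linear $r$-fold van Kampen--Flores conjecture asserts that for affine maps the condition on $r$ is unnecessary.

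Theorem \ref{thm:main} disproves this conjecture for every $r$ which is not a prime power. It also determines how many additional points suffice in all dimensions. The optimal number is $r-1$ if $r$ is a prime power and $2r-4$ if $r$ is twice an odd prime power. For every other $r$ no bounded number suffices. The counterexamples come from a Fourier perturbation of the Cauchy distribution, which converts an equivariant map into a point configuration. The positive result rests on the equivariant cohomology of the complex of partitions without a common point.

As a consequence, the topological Tverberg conjecture fails already for maps which are affine in all coordinates but one (Theorem \ref{thm:one}). This proof of its failure uses no Whitney trick.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{Tverberg $r$-tuple} of a map $f:\Delta^{n-1}\to\R^d$, defined on a simplex with $n$ vertices, is a family of $r$ pairwise disjoint faces whose images have a common point. The basic existence result combines Tverberg's theorem with its topological extension.

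\begin{thm}\label{thm:tv}{\rm (\cite{Tv,BSS,Oz,Vol1})}
Let $r\geq2$ and $d\geq1$. Every affine map $\Delta^{(r-1)(d+1)}\to\R^d$ has a Tverberg $r$-tuple. If $r$ is a prime power, so does every continuous map.
\end{thm}

With $r-1$ further vertices the faces can be chosen of the smallest dimension that general position allows. This is the \emph{generalized van Kampen--Flores theorem}.

\begin{thm}\label{thm:vkf}{\rm (\cite{Sar1,Vol2}, see also \cite{BFZ1})}
Let $r$ be a prime power and $d\geq1$. Every continuous map $\Delta^{(r-1)(d+2)}\to\R^d$ has a Tverberg $r$-tuple whose faces have dimension at most $\lceil (r-1)d/r\rceil$.
\end{thm}

Theorem \ref{thm:vkf} was refined by Joji\'c, Vre\'cica and \v{Z}ivaljevi\'c \cite{JVZ}, and given a colored form by Joji\'c, Panina and \v{Z}ivaljevi\'c \cite[Theorem 1.6]{JPZ}. These results again assume that $r$ is a prime power.

For continuous maps the assumption is necessary. Mabillard and Wagner \cite{MW}, building on \"Ozaydin \cite{Oz}, showed this for Theorem \ref{thm:vkf}, and the same then follows for Theorem \ref{thm:tv} \cite{Gro,BFZ2}. Their maps are produced by an $r$-fold Whitney trick and give no information about point sets. Since Tverberg's theorem holds for all $r$, it is natural to expect the following statement, the \emph{linear $r$-fold van Kampen--Flores conjecture} (see \cite[Section 3]{Sk}).

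\begin{conj}\label{conj}
Let $r\geq2$ and $k\geq1$. Any $(r-1)(rk+2)+1$ points in $\R^{rk}$ contain $r$ pairwise disjoint subsets of size $(r-1)k+1$ whose convex hulls have a common point.
\end{conj}

Blagojevi\'c, Frick and Sadovek \cite{BFS} deduced from P\'or's universality theorem \cite{Por} that such subsets exist for every $r$ once the number of points is sufficiently large. Several other results, long known only for prime powers, were recently proved for affine maps and all $r$ \cite{AK2,BB1,BB2}. In the opposite direction, Sober\'on \cite{Sob} found an affine counterexample to the optimal colored Tverberg theorem for $r=4$. To our knowledge Conjecture \ref{conj} was open for every $r$ which is not a prime power.

\subsection*{Tverberg partitions into parts of equal size}

For $n=(r-1)(d+2)+1$ we have $\lceil(r-1)d/r\rceil+1=\lfloor n/r\rfloor$. So Theorem \ref{thm:vkf} and Conjecture \ref{conj} both ask for $r$ sets of at most $n/r$ points. Such sets can be enlarged to a partition of all $n$ points into parts whose sizes differ by at most one. Our main result determines how many points beyond Tverberg's bound force such a partition. Put
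\[
s(r)=\begin{cases}
r-1 & \text{if $r$ is a prime power,}\\
2r-4 & \text{if $r$ is twice an odd prime power,}\\
\infty & \text{otherwise.}
\end{cases}
\]

\begin{thm}\label{thm:main}
Let $r\geq2$ and $s\geq0$ be integers, and write $n=(r-1)(d+1)+1+s$.
\begin{enumerate}
\item[{\rm (1)}] If $s\geq s(r)$, then for every $d\geq1$ any $n$ points in $\R^d$ contain $r$ pairwise disjoint subsets, each of size at most $n/r$, whose convex hulls have a common point.
\item[{\rm (2)}] If $s<s(r)$, then there are $\varepsilon>0$ and $d_0$ with the following property. For every $d\geq d_0$ there is a set of $n$ points in general position in $\R^d$ such that among any $r$ pairwise disjoint subsets, whose convex hulls have a common point, one has more than $(1+\varepsilon)n/r$ elements.
\end{enumerate}
\end{thm}

For prime powers part (1) is known. Every other $r$ is at least $6$ and satisfies $s(r)>r-1$, so part (2) applies with $s=r-1$.

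\begin{cor}\label{cor}
Conjecture \ref{conj} holds for a given $r$ and all $k$ if and only if $r$ is a prime power. For every other $r$ it fails for all sufficiently large $k$.
\end{cor}

The dimension bound fails by an amount linear in $d$. Hence the prime power hypothesis in the theorems of \cite{JVZ} and \cite[Theorem 1.6]{JPZ} cannot be dropped even for affine maps, whatever the coloring.

Part (1) for twice an odd prime power has no continuous analogue. For such $r$ and continuous maps, no bounded number of additional vertices guarantees even one Tverberg $r$-tuple \cite{AKS}.

\medskip\noindent
{\bf Example A:} Tverberg's theorem for $r=6$ needs $5d+6$ points, and Conjecture \ref{conj} predicts that $5d+11$ points give six parts of equal size. By Theorem \ref{thm:main}, $5d+13$ points do not suffice for large $d$, while $5d+14$ points suffice for every $d$. For $r=12$ there is no constant $C$ such that $11d+C$ points suffice in all dimensions.

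\subsection*{Maps with one non-affine coordinate}

Theorem \ref{thm:main} has a companion which lies between the two halves of Theorem \ref{thm:tv}. Let $\varphi_k:\Delta^{n-1}\to\R$ be the sum of the $k$ largest barycentric coordinates. This function is convex and piecewise linear.

\begin{thm}\label{thm:one}
Let $r$, $s$ and $n$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[{\rm (1)}] If $s\geq s(r)$ and $d\geq1$, then for every affine map $a:\Delta^{n-1}\to\R^d$ and every continuous function $\varphi:\Delta^{n-1}\to\R$ the map $(a,\varphi):\Delta^{n-1}\to\R^{d+1}$ has a Tverberg $r$-tuple.
\item[{\rm (2)}] If $s<s(r)$ and $d$ is sufficiently large, there is an affine map $a:\Delta^{n-1}\to\R^d$ such that $(a,\varphi_{\lfloor n/r\rfloor})$ has no Tverberg $r$-tuple.
\end{enumerate}
\end{thm}

If $r$ is not a prime power, part (2) with $s=r-1$ is a counterexample to the topological Tverberg conjecture in $\R^{d+1}$. The only topological input it needs is \"Ozaydin's theorem.

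Our proof gives no explicit value of $d_0$. In particular it does not decide Conjecture \ref{conj} for small $k$.

\medskip
The paper is arranged as follows. Section \ref{sec:maps} states three results about equivariant maps, and Section \ref{sec:deduce} derives Theorems \ref{thm:main} and \ref{thm:one} from them. In Section \ref{sec:fans} we turn an equivariant map into a measure, and in Section \ref{sec:points} we turn the measure into a point set. Section \ref{sec:bu} proves the Borsuk--Ulam type theorem behind the positive results. Section \ref{sec:exist} supplies the equivariant maps needed for the counterexamples.

\section{Tverberg complexes and equivariant maps}\label{sec:maps}

We regard $\Delta^{n-1}$ as the set of probability vectors in $\R^n$. Its $r$-fold deleted product is
\[
D_n=\{x=(x_1,\dots,x_r)\in(\Delta^{n-1})^r : \text{the $x_i$ have pairwise disjoint supports}\}.
\]
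The \emph{Tverberg complex} of an affine map $a:\Delta^{n-1}\to\R^d$ is
\[
X(a)=\{x\in D_n : a(x_1)=\dots=a(x_r)\}.
\]
It is a finite complex of convex polytopes, and the symmetric group $S_r$ acts on it freely. Let $W=\{\xi\in\R^r:\sum\xi_i=0\}$ be the standard representation of $S_r$, with unit sphere $S(W)\cong S^{r-2}$. We say that $a$ is in \emph{general position} if any $d+1$ vertices have affinely independent images.

The positive results follow from a theorem of Borsuk--Ulam type.

\begin{thm}\label{thm:bu}
Suppose that $s(r)<\infty$, $d\geq1$ and $n\geq(r-1)(d+1)+1+s(r)$. If $a:\Delta^{n-1}\to\R^d$ is affine and in general position, then there is no $S_r$-equivariant map $X(a)\to S(W)$.
\end{thm}

The existence of an equivariant map usually shows only that a method of proof fails. The next theorem shows that here it produces an affine counterexample.

\begin{thm}\label{thm:real}
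Let $r\geq2$ and $s\geq0$. Suppose that every finite free $S_r$-CW complex of dimension at most $s$ admits an $S_r$-equivariant map to $S(W)$. Then the conclusion of Theorem \ref{thm:main}(2) holds.
\end{thm}

The required maps exist exactly in the range left open by Theorem \ref{thm:bu}.

\begin{prop}\label{prop:exist}
If $s<s(r)$, then every finite free $S_r$-CW complex of dimension at most $s$ admits an $S_r$-equivariant map to $S(W)$.
\end{prop}

Most of Proposition \ref{prop:exist} is due to \"Ozaydin \cite{Oz} and to Avvakumov and Kudrya \cite{AKu}. That twice prime powers form an exceptional class for maps to $S(W)$ was discovered by Avvakumov, Karasev and Kudrya \cite{AK1,AKu} in their work on fair division.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:one}}\label{sec:deduce}

We begin with Theorem \ref{thm:one}(1). Let $a$ be in general position, and suppose that $(a,\varphi)$ has no Tverberg $r$-tuple. Then the vector $(\varphi(x_1),\dots,\varphi(x_r))$ is non-constant for every $x\in X(a)$. Projecting it to $W$ and normalizing gives an equivariant map $X(a)\to S(W)$, contrary to Theorem \ref{thm:bu}. An arbitrary affine map is a limit of maps in general position, and $D_n$ is compact, so the general case follows.

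Now put $k=\lfloor n/r\rfloor$. A probability vector $v$ satisfies $\varphi_k(v)=1$ exactly when its support has at most $k$ elements. For every $x\in D_n$ at least one $x_i$ has such a support. Consequently
\begin{equation}\label{eq:constraint}
\varphi_k(x_1)=\dots=\varphi_k(x_r)\quad\Longleftrightarrow\quad |{\rm supp}\,x_i|\leq k\ \text{ for all } i .
\end{equation}
This is an instance of the method of constraints \cite{Gro,BFZ1}. By (\ref{eq:constraint}), Theorem \ref{thm:one}(1) implies Theorem \ref{thm:main}(1).

Theorem \ref{thm:main}(2) is the combination of Theorem \ref{thm:real} and Proposition \ref{prop:exist}. It implies Theorem \ref{thm:one}(2), again by (\ref{eq:constraint}). \hfill$\square$

\section{Conical fans and the Cauchy distribution}\label{sec:fans}

A tuple $x\in D_m$ divides $\R^m$ into the $r$ closed cones
\[
C_i(x)=\{c\in\R^m:\langle c,x_i\rangle\geq\langle c,x_j\rangle\ \text{for all } j\},\qquad i=1,\dots,r .
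\]
Our aim is a probability measure on $\R^m$ which is not split equally by any of these fans, as $x$ runs over a suitable Tverberg complex.

For $\xi\in W$ write $\xi\cdot x=\sum_j\xi_jx_j\in\R^m$, and put
\[
U(x)=\{\xi\cdot x:\xi\in W\},\qquad W^\circ=\{\xi\in W:\xi_1\xi_2\cdots\xi_r\neq0\}.
\]
The space $U(x)$ has dimension $r-1$, and it determines $x$ up to a permutation. Indeed, its non-zero vectors with inclusion-minimal support are the multiples of the differences $x_i-x_j$, and their normalized positive parts are the vectors $x_i$.

\subsection{A generic Tverberg complex}

Fix $r\geq2$ and $s\geq0$, and set
\[
d_1=r+s+1,\qquad m=(r-1)(d_1+1)+1+s .
\]
Note that $rd_1=m+1$. For a linear map $A:\R^m\to\R^{d_1}$ let $X(A)$ be the Tverberg complex of its restriction to $\Delta^{m-1}$. Thus $x\in X(A)$ means $U(x)\subseteq\ker A$.

\begin{lema}\label{lem:generic}
There is a linear map $A:\R^m\to\R^{d_1}$ such that $X=X(A)$ has the following properties.
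\begin{enumerate}
\item[{\rm (1)}] $\dim X\leq s$.
\item[{\rm (2)}] If $x,x'\in X$, $\xi\in W^\circ$ and $\xi\cdot x\in U(x')$, then $x'$ is a permutation of $x$.
\end{enumerate}
\end{lema}

\noindent{\bf Proof:} We count dimensions of semialgebraic sets. The maps $A$ form a space of dimension $md_1$, and vanishing on a given $j$-dimensional subspace is a linear condition of codimension $jd_1$. Hence the set of pairs $(A,x)$ with $x\in X(A)$ has dimension
\[
(m-r)+md_1-(r-1)d_1=md_1+s .
\]
So (1) holds for all $A$ outside a set of dimension less than $md_1$.

Let $P\subset D_m\times D_m$ consist of the pairs $(x,x')$ such that $U(x)\neq U(x')$ and $w=\xi\cdot x=\xi'\cdot x'$ for some $\xi\in W^\circ$ and $\xi'\in W$. Fix the supports of all $x_i$ and $x_i'$, and the set $I=\{i:\xi'_i=0\}$. Each $x_i$ is the normalized restriction of $w$ to its support, and so is each $x'_i$ with $i\notin I$. For $i\in I$ the support of $x'_i$ is disjoint from that of $w$. The pair $(x,x')$ is therefore determined by the single vector $w+\sum_{i\in I}x'_i\in\R^m$. This shows that $\dim P\leq m$.

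For $(x,x')\in P$ the space $U(x)+U(x')$ has dimension at least $r$. The maps $A$ which vanish on one of these spaces thus form a set of dimension at most $m+md_1-rd_1<md_1$. Any $A$ outside the two exceptional sets has both properties. \hfill$\square$

\subsection{The measure of a cone}

Fix $A$ and $X$ as in Lemma \ref{lem:generic}, and consider the subsets of $\R^m$
\[
Y=\{\xi\cdot x: x\in X,\ \xi\in W\},\qquad Y_0=\{\xi\cdot x: x\in X,\ \xi\in W\setminus W^\circ\}.
\]
Since $X$ is compact and $\|\xi\cdot x\|_1=\|\xi\|_1$, the map $(x,\xi)\mapsto\xi\cdot x$ is proper. In particular $Y$ and $Y_0$ are closed. Let $d\xi$ be the Lebesgue measure on $W$ in any $r-1$ of the coordinates. It does not depend on which coordinate is omitted.

\begin{lema}\label{lem:fourier}
Let $G:\R^m\to\R$ be smooth, with compact support disjoint from $Y_0$. There is a real Schwartz function $g$ on $\R^m$ such that for all $x\in X$ and all $i$,
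\begin{equation}\label{eq:cone}
\int_{C_i(x)}g(c)\,dc=\int_W G(\xi\cdot x)\,\frac{\xi_i}{\xi_1\cdots\xi_r}\,d\xi .
\end{equation}
Moreover, $g$ can be chosen with $\int_{\R^m}g=0$.
\end{lema}

\noindent{\bf Proof:} Let $g_0$ be the complex Schwartz function whose Fourier transform $\int g_0(c)e^{-\im\langle w,c\rangle}dc$ is $G(w)$. Fix $x$ and $i$. The linear map $c\mapsto z=(\langle c,x_i-x_j\rangle)_{j\neq i}$ sends $\R^m$ onto $\R^{r-1}$, and $C_i(x)$ is the preimage of the orthant $\{z\geq0\}$. It pushes the density $g_0$ forward to a Schwartz function $f$ with
\[
\widehat f(\eta)=G\Big(\sum_{j\neq i}\eta_j(x_i-x_j)\Big)=G(\xi\cdot x),
\]
where $\xi\in W$ is defined by $\xi_j=-\eta_j$ for $j\neq i$.

The function $\widehat f$ has compact support and vanishes near the hyperplanes $\eta_j=0$. So there is a Schwartz function $F$ with $\widehat F=\widehat f/\prod_{j\neq i}(\im\,\eta_j)$. Then $f$ is obtained by differentiating $F$ once in each variable, and
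\[
\int_{C_i(x)}g_0=\int_{z\geq0}f=(-1)^{r-1}F(0)=(2\pi\im)^{1-r}\int_W\frac{G(\xi\cdot x)}{\prod_{j\neq i}\xi_j}\,d\xi .
\]
The real part $g$ of $(2\pi\im)^{r-1}g_0$ satisfies (\ref{eq:cone}). Finally, $X$ is non-empty by Tverberg's theorem, so $0\in Y_0$ and $\int g_0=G(0)=0$. \hfill$\square$

\subsection{A measure which no fan splits equally}

\begin{prop}\label{prop:measure}
Suppose that there is an $S_r$-equivariant map $h:X\to S(W)$. Then there are a probability measure $\mu$ on $\R^m$ and a number $\delta>0$ such that
\[
\min_i\mu(C_i(x))\leq\frac1r-2\delta\qquad\text{for all } x\in X .
\]
\end{prop}

\noindent{\bf Proof:} We start from a measure which is split equally by all the fans. Let
\[
\gamma(c)=\prod_{v=1}^m\frac1{\pi(1+c_v^2)} .
\]
If $c$ has density $\gamma$, its coordinates are independent standard Cauchy variables. A convex combination of such variables is again standard Cauchy. Since the $x_i$ have disjoint supports, the variables $\langle c,x_1\rangle,\dots,\langle c,x_r\rangle$ are independent and have the same continuous distribution. Therefore
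\begin{equation}\label{eq:neutral}
\int_{C_i(x)}\gamma=\frac1r\qquad\text{for all $x\in D_m$ and all $i$.}
\end{equation}

Next we perturb $\gamma$ in the direction prescribed by $h$. Choose a continuous, $S_r$-invariant function $\rho\geq0$ on $W$, not identically zero, with compact support in $W^\circ$. Define $G_0:Y\to\R$ by
\[
G_0(\xi\cdot x)=\rho(\xi)\,\langle h(x),\xi\rangle\,\xi_1\cdots\xi_r .
\]
To see that $G_0$ is well defined, suppose that $\xi\cdot x=\xi'\cdot x'$. If neither $\xi$ nor $\xi'$ lies in $W^\circ$, both values are zero. Otherwise Lemma \ref{lem:generic}(2) shows that $x'$ is a permutation of $x$. The $x_i$ are linearly independent, so $\xi'$ is the same permutation of $\xi$, and the values agree because $h$ is equivariant.

A proper surjection onto $Y$ is a quotient map, so $G_0$ is continuous. Its support is compact, and by the argument just given it is disjoint from $Y_0$.

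For a continuous function $G$ on $Y$ with compact support disjoint from $Y_0$ put
\[
T_G(x)=\int_WG(\xi\cdot x)\,\frac{\langle h(x),\xi\rangle}{\xi_1\cdots\xi_r}\,d\xi .
\]
Then $T_{G_0}(x)=\int_W\rho(\xi)\langle h(x),\xi\rangle^2d\xi$ is a positive continuous function on $X$.

Let $V\subset\R^m$ be a bounded open neighborhood of the support of $G_0$ with $\overline V\cap Y_0=\emptyset$. By the Tietze extension theorem and smoothing, $G_0$ is a uniform limit, on $Y$, of smooth functions $G$ supported in $V$. The set $\{(x,\xi):\xi\cdot x\in\overline V\}$ is a compact subset of $X\times W^\circ$, and the fraction in the definition of $T_G$ is bounded on it. Hence $T_G$ tends to $T_{G_0}$ uniformly. We may therefore fix a smooth $G$, supported in $V$, and $\kappa>0$ such that $T_G\geq\kappa$ on $X$.

Let $g$ be given by Lemma \ref{lem:fourier}. It decays faster than any power, so $\gamma+\lambda g$ is a probability density for some small $\lambda>0$. Let $\mu$ be the corresponding measure, and put $u_i(x)=\mu(C_i(x))-1/r$. The cones overlap in null sets, so $u(x)\in W$. By (\ref{eq:cone}) and (\ref{eq:neutral}),
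\[
\langle h(x),u(x)\rangle=\lambda T_G(x)\geq\lambda\kappa .
\]
Thus $\|u(x)\|\geq\lambda\kappa$. The coordinates of $u(x)$ sum to zero, so the smallest of them is at most $-\lambda\kappa/(2r)$. \hfill$\square$

\section{Proof of Theorem \ref{thm:real}}\label{sec:points}

Take $d_1$, $m$, $A$ and $X$ from Lemma \ref{lem:generic}. The complex $X$ is free and has dimension at most $s$, so by hypothesis it maps equivariantly to $S(W)$. Let $\mu$ and $\delta$ be given by Proposition \ref{prop:measure}.

Each cone $C_i(x)$ is an intersection of $r-1$ closed halfspaces, and such sets form a class of finite VC-dimension. By the Vapnik--Chervonenkis theorem \cite{VC}, for every sufficiently large $M$ there are $c^1,\dots,c^M\in\R^m$ whose empirical measure differs from $\mu$ by at most $\delta$ on all these cones. So for every $x\in X$ there is an index $i$ with
\begin{equation}\label{eq:sample}
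|\{l: c^l\notin C_i(x)\}|\geq\Big(1-\frac1r+\delta\Big)M .
\end{equation}

We use each $c^l$ as a new coordinate. As in the standard way of raising the dimension in Tverberg's theorem (see \cite{dL}), each new coordinate comes with $r-1$ new points. Put $d=d_1+M$, write $\mathbf e_j$ for standard basis vectors, and consider the following vectors in $\R\times\R^{d_1}\times\R^M=\R^{d+1}$:
\begin{itemize}
\item the \emph{base vectors} $b_v=(1,\,A\mathbf e_v,\,(c^1_v,\dots,c^M_v))$ for $v=1,\dots,m$;
\item for each $l=1,\dots,M$, a \emph{cluster} of $r-1$ copies of $(0,0,\mathbf e_l)$.
\end{itemize}
Their number is $m+(r-1)M=(r-1)(d+1)+1+s=n$.

For large $K$, the linear functional equal to $K$ times the first coordinate plus the sum of the last $M$ coordinates is positive on all these vectors. Rescale the vectors into the hyperplane where it equals $1$. This gives $n$ labelled points in a $d$-dimensional affine space.

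Let $B_1,\dots,B_r$ be pairwise disjoint sets of labels whose points have intersecting convex hulls. Then some non-zero vector $z=(z_0,z',(z_1,\dots,z_M))$ is, for each $i$, a non-negative combination of the vectors in $B_i$. Note that every cluster is missed by at least one of the $r$ sets.

If $z_0=0$, then all base vectors have coefficient zero, so $z'=0$. A set which misses the $l$-th cluster gives $z_l=0$. Hence $z=0$, which is excluded. We may therefore assume that $z_0=1$.

The coefficients of the base vectors in the $i$-th combination now form a probability vector $x_i$. These vectors have disjoint supports and $Ax_i=z'$, so $x=(x_1,\dots,x_r)\in X$. For all $l$ and $i$ we have
\[
z_l=\langle c^l,x_i\rangle+t_{li},
\]
where $t_{li}\geq0$ is the total coefficient of the $l$-th cluster in the $i$-th combination. For each $l$ some $t_{li}$ vanishes, so $z_l=\max_j\langle c^l,x_j\rangle$. If $c^l\notin C_i(x)$, then $t_{li}>0$, and $B_i$ contains a member of the $l$-th cluster. By (\ref{eq:sample}), some $B_i$ has at least $(1-1/r+\delta)M$ elements.

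On the other hand $n/r=(1-1/r)M+O(1)$ as $M\to\infty$. Hence $|B_i|>(1+\delta)n/r$ for all large $M$, that is, for all large $d$.

Finally, having an empty intersection is an open condition on the convex hulls, and there are only finitely many families $B_1,\dots,B_r$. A small perturbation therefore makes the points distinct and puts them in general position, without creating a new intersecting family. The theorem follows with $\varepsilon=\delta$. \hfill$\square$

\section{Proof of Theorem \ref{thm:bu}}\label{sec:bu}

Write $r=p^k$ or $r=2p^k$, where $p$ is odd in the second case. All homology and cohomology groups have coefficients in $\F_p$. Put $N=(r-1)(d+1)$, and let $a_1,\dots,a_n\in\R^d$ be the images of the vertices. The hypothesis reads $n-1\geq N+s(r)$. In particular $N\leq n-2$.

Let $J=[r]^{\ast n}$ be the deleted join. Its simplices are the tuples $\sigma=(B_1,\dots,B_r)$ of pairwise disjoint subsets of $[n]$, not all empty, and it is $(n-2)$-connected. Let $Z\subset J$ be the subcomplex of those $\sigma$ for which the $r$ sets ${\rm conv}\{a_v:v\in B_i\}$ have no common point.

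The use of this \emph{zero-avoiding complex}, and of classes dual to the fixed points of a sphere, follows the approach of \cite{BB1} to affine Tverberg theorems. The point needed here is that the pair $(J,Z)$ has the cohomology of a single Thom class in a range of degrees which grows with $n$.

\subsection{Homology of the zero-avoiding complex}

\begin{lema}\label{lem:Z}
For $j\leq n-2$, the group $H^j(J,Z)$ is $\F_p$ if $j=N$ and is zero otherwise.
\end{lema}

\noindent{\bf Proof:} Let $E$ be the space of $r$-tuples $y=(y_1,\dots,y_r)$ of affine functions on $\R^d$ with $\sum y_i=0$. It has dimension $N$ and is dual to $\R^{d+1}\otimes W$. Let $w_i$ be the orthogonal projection of $\mathbf e_i$ to $W$. By Sarkaria's lemma \cite{Sar2}, $\sigma$ lies in $Z$ if and only if the convex hull of the vectors $(1,a_v)\otimes w_i$, $v\in B_i$, misses the origin. By separation, this happens if and only if the set
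\[
O_\sigma=\{y\in S(E): y_i(a_v)>0\ \text{for all $i$ and all $v\in B_i$}\}
\]
is non-empty. In that case $O_\sigma$ is an intersection of open hemispheres, homeomorphic to $\R^{N-1}$.

The hyperplanes $y_i(a_v)=0$ cut the sphere $S(E)\cong S^{N-1}$ into a regular cell complex. For an open cell $C$ let $J_C\subseteq Z$ be the subcomplex of all $\sigma$ with $C\subseteq O_\sigma$. It is the join over $v\in[n]$ of the sets $\{i: y_i(a_v)>0\}$, for any $y\in C$. Since $\sum y_i=0$, such a set is empty only if $y_i(a_v)=0$ for all $i$. Let $\nu(C)$ be the number of indices $v$ with this property. General position gives
\begin{equation}\label{eq:codim}
\nu(C)\leq d,\qquad {\rm codim}\,C\geq(r-1)\nu(C)\geq\nu(C).
\end{equation}
Being a join of $n-\nu(C)$ non-empty sets, $J_C$ has no reduced homology in degrees below $n-\nu(C)-1$.

If $C$ is a face of $C'$, then $J_C\subseteq J_{C'}$. We can therefore form the double complex
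\[
K_{c,j}=\bigoplus_{{\rm codim}\,C=c}C_j(J_C).
\]
One differential is the simplicial boundary. The other is the cellular coboundary of $S(E)$ combined with the inclusions $J_C\subseteq J_{C'}$. We compute the homology of the total complex $K$ in two ways.

First, fix a simplex $\sigma\in Z$. Its copies in $K$ are indexed by the cells contained in $O_\sigma$. With the second differential they form the complex computing the compactly supported cohomology of $O_\sigma$, which is $\F_p$ concentrated at $c=0$. Orient all top cells by an orientation of $S(E)$. The map $K\to C_*(Z)$ which adds up the terms with $c=0$ is then a chain map, and by the preceding remark it is an isomorphism in homology.

Second, the augmentations $C_0(J_C)\to\F_p$ map $K$ onto the cellular cochain complex of $S(E)$, graded by codimension. By Poincar\'e duality the homology of this quotient is $H_*(S^{N-1})$. With respect to the simplicial boundary, the kernel has homology $\bigoplus_C\widetilde H_j(J_C)$. By (\ref{eq:codim}) this homology lies in total degrees at least
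\[
{\rm codim}\,C+n-\nu(C)-1\geq n-1 .
\]
So the kernel has no total homology in degrees up to $n-2$.

It follows that $H_j(Z)\cong H_j(S^{N-1})$ for $j\leq n-2$. Since $J$ is $(n-2)$-connected, $H_j(J,Z)\cong\widetilde H_{j-1}(Z)$ in the same range, and the lemma follows. \hfill$\square$

\subsection{A module over the cohomology of the Tverberg complex}

Let $\Gamma=(\Z/p)^k$ act on $[r]$ by translations, where $[r]$ is identified with $\Gamma$ if $r=p^k$ and with $\Gamma\times\{+,-\}$ if $r=2p^k$. Consider the Borel cohomology
\[
\mathcal M=H^*_\Gamma(J,Z),
\]
a module over $H^*(B\Gamma)$. By Lemma \ref{lem:Z}, the Serre spectral sequence for $\mathcal M$ has non-zero terms only in row $N$ and in rows at least $n-1$. Row $N$ is $H^*(B\Gamma)$, because a $p$-group acts trivially on $\F_p$. A non-zero differential can reach this row only in total degree at least $n$. So for a generator $u$ of $\mathcal M^N\cong\F_p$, the map
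\begin{equation}\label{eq:thom}
H^j(B\Gamma)\longrightarrow\mathcal M^{N+j},\qquad\beta\longmapsto\beta u,
\end{equation}
is bijective if $N+j\leq n-2$ and injective if $N+j\leq n-1$.

Let $X'$ be the subcomplex of the barycentric subdivision of $J$ spanned by the barycenters of the simplices outside $Z$, and let $O=J\setminus Z$. There are the usual equivariant deformation retractions of $O$ onto $X'$ and of $J\setminus X'$ onto $Z$. By excision,
\[
\mathcal M\cong H^*_\Gamma(J,J\setminus X')\cong H^*_\Gamma(O,O\setminus X').
\]
Hence $\mathcal M$ is a module over $H^*_\Gamma(O)$.

For a simplex $\sigma=(B_1,\dots,B_r)$ outside $Z$, the tuples $x\in X(a)$ with ${\rm supp}\,x_i\subseteq B_i$ form a non-empty convex polytope, which grows with $\sigma$. Send the barycenter of $\sigma$ to the centroid of this polytope and extend linearly. This defines an $S_r$-equivariant map $X'\to X(a)$.

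Suppose now that there is an equivariant map $X(a)\to S(W)$. By composition we obtain an $S_r$-equivariant map
\[
\psi:O\longrightarrow S(W).
\]
Through $\psi$, the module $\mathcal M$ becomes a module over $H^*_\Gamma(S(W))$.

We shall use the standard fact that a real representation of $\Gamma$ without non-zero fixed vectors has a non-nilpotent Euler class in $H^*(B\Gamma)$. Indeed, this class is a product of non-zero linear forms in a polynomial subalgebra.

\subsection{Prime powers}

If $r=p^k$, then $\Gamma$ fixes no non-zero vector of $W$. The Euler class $e(W)\in H^{r-1}(B\Gamma)$ is non-zero, and it vanishes in $H^*_\Gamma(S(W))$. Hence $e(W)u=0$. Since $N+r-1\leq n-1$, this contradicts the injectivity of (\ref{eq:thom}).

\subsection{Twice odd prime powers}

Let $r=2q$ with $q=p^k$ odd. Then $W=W'\oplus L$. Here $W'$ consists of the vectors with zero sum on each of the halves $\Gamma\times\{+\}$ and $\Gamma\times\{-\}$, and $L$ is the line of vectors which are constant on each half. The group $\Gamma$ fixes $L$ pointwise and has no non-zero fixed vector in $W'$. Let $e=e(W')\in H^{r-2}(B\Gamma)$. Then $e^2\neq0$.

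The projection $S(W)\to W'$ vanishes only at the two unit vectors $P_+,P_-$ of $L$. So the Thom class of $W'$ pulls back to an element of
\[
H^{r-2}_\Gamma\big(S(W),S(W)\setminus\{P_+,P_-\}\big)=\bigoplus_{\pm}H^{r-2}_\Gamma\big(S(W),S(W)\setminus\{P_\pm\}\big).
\]
Let $\alpha_+,\alpha_-\in H^{r-2}_\Gamma(S(W))$ be the images of its two components. Their sum is the Euler class, and their supports are disjoint, so
\begin{equation}\label{eq:alpha}
\alpha_++\alpha_-=e,\qquad\alpha_+\alpha_-=0 .
\end{equation}

Let $\tau\in S_r$ be the involution which exchanges $(g,+)$ and $(g,-)$ for all $g\in\Gamma$. It commutes with $\Gamma$, so it acts on all the Borel cohomology groups above. This action preserves products and is trivial on $H^*(B\Gamma)$. The involution exchanges $P_+$ and $P_-$. It preserves the orientation of $W'$, because it swaps two summands of even dimension $q-1$. Hence $\tau^*\alpha_+=\alpha_-$. Also $\tau^*u=\pm u$, because $\mathcal M^N$ is one-dimensional.

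By hypothesis $N+2r-4\leq n-1$, and so $N+r-2\leq n-2$. By (\ref{eq:thom}) there is $\beta\in H^{r-2}(B\Gamma)$ with $\alpha_+u=\beta u$. Applying $\tau^*$ and using the equivariance of $\psi$, we get $\alpha_-u=\beta u$. Now (\ref{eq:alpha}) gives
\[
eu=2\beta u,\qquad 0=\alpha_+\alpha_-u=\beta^2u .
\]
Both identities lie in degrees at most $N+2r-4\leq n-1$, where (\ref{eq:thom}) is injective. Therefore $e=2\beta$ and $\beta^2=0$. This contradicts $e^2\neq0$ and completes the proof of Theorem \ref{thm:bu}. \hfill$\square$

\section{Proof of Proposition \ref{prop:exist}}\label{sec:exist}

Let $X$ be a finite free $S_r$-CW complex of dimension at most $s$.

If $r$ is a prime power, then $s\leq r-2$. The sphere $S(W)$ is $(r-3)$-connected, so a map can be built one orbit of cells at a time.

If $r$ is neither a prime power nor twice a prime power, we use the theorem of Avvakumov and Kudrya \cite{AKu}. It states that, for such $r$, every compact Hausdorff space with a free $S_r$-action has an equivariant map to $\R^r$ which avoids the diagonal. Projection to $W$ and normalization give a map to $S(W)$.

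It remains to treat twice odd prime powers, with $s\leq2r-5$. The argument works for every $r$ which is not a prime power. It is \"Ozaydin's transfer argument \cite{Oz}, carried out in stable cohomotopy. For $s\leq r-1$, which is all that Corollary \ref{cor} requires, the result is \"Ozaydin's theorem itself.

Equivariant maps $X\to S(W)$ correspond to unit sections of the vector bundle $\zeta=X\times_{S_r}W$, of rank $r-1$, over $B=X/S_r$. We use the following consequence of the Freudenthal suspension theorem \cite[Part II, Section 4]{CJ}: a vector bundle $\zeta$ of rank $\ell$ over a finite complex of dimension less than $2(\ell-1)$ has a nowhere zero section if and only if its stable cohomotopy Euler class $\chi(\zeta)$ vanishes. It applies here because $\dim B\leq2r-5$.

For $0<j<r$ consider the covering $\pi_j:X/(S_j\times S_{r-j})\to B$, of degree $\binom rj$. The group $S_j\times S_{r-j}$ fixes a non-zero vector of $W$, so $\pi_j^*\chi(\zeta)=0$. Let $t_j=\pi_{j!}(1)$ be the transfer of the unit, an element of the stable cohomotopy ring $\omega^0(B)$. The projection formula gives
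\[
t_j\,\chi(\zeta)=\pi_{j!}\pi_j^*\chi(\zeta)=0 .
\]
Since $r$ is not a prime power, there are integers $k_j$ with $\sum_jk_j\binom rj=1$. The element $t=\sum_jk_jt_j$ restricts to $1$ at every point of $B$. As $B$ is a finite complex, $1-t$ is nilpotent, and so $t$ is invertible. From $t\,\chi(\zeta)=0$ we conclude that $\chi(\zeta)=0$. \hfill$\square$

\end{document}
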